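\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,chngcntr}
\counterwithout{subsection}{section}
\counterwithin{equation}{subsection}
\renewcommand{\thesection}{\Alph{section}}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem*{example}{Example}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\fS}{\mathfrak S}
\newcommand{\eps}{\varepsilon}
\newcommand{\sd}{\mathsf d}
\newcommand{\sm}{\mathrm{sm}}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\medskip\noindent\textit{Step #1.}}
\DeclareMathOperator{\tr}{tr}
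\DeclareMathOperator{\rk}{rk}

\begin{document}

\title[Modularity of Noether--Lefschetz cycles]{Modularity of Noether--Lefschetz cycles for degenerating Hodge structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the theorem of Kudla and Millson across the boundary, for every polarized integral variation of Hodge structure of weight two on a quasi-projective manifold. Their theta series, in any genus, defines a closed current on every normal crossing compactification. Its cohomology class is a non-holomorphic Siegel modular form, whose holomorphic part is the generating series of algebraic cycles that count Hodge classes and limit Hodge classes. This series is quasimodular away from the locus where the local monodromy has a Jordan block of size three. There is no restriction on $h^{2,0}$ or on the dimension of the base.
\end{abstract}

\maketitle

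\section{Overview}

\subsection{Noether--Lefschetz loci of surfaces}

In a family of smooth projective surfaces of geometric genus $p$, a class in $H^2$ has type $(1,1)$ where its $p$ periods vanish. The primitive classes with a given self-intersection number therefore define a virtual cycle of codimension $p$ on the base. When the base is compact, the cohomology classes of these cycles are the Fourier coefficients of a modular form, by the work of Kudla and Millson \cite{KM}.

Most families of interest have singular members. The surfaces in a linear system on a Calabi--Yau threefold are a case in point: here a modularity theorem is expected because of S-duality \cite{FT}. Singular members cause two difficulties. The theta series of Kudla and Millson becomes singular along the boundary, and Hodge classes can escape into the boundary.

\begin{example}
Write $E_j$ for the elliptic curve with invariant $j$. Consider the surfaces $E_j\times E_{j'}$ over the $j$-line, where $j'=(1+c)j+1$ and $c$ is small. The two factors are isomorphic at $j=-1/c$. For $c=0$ there is no such point, although the monodromy at infinity has not changed. The graph of the isomorphism now gives a Hodge class in the limit mixed Hodge structure, and a count that is independent of $c$ has to include it.
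\end{example}

\subsection{Statement of the problem}

Let $X$ be a smooth complex projective variety of dimension $n$, let $D$ be a simple normal crossing divisor, and put $X_0=X\setminus D$. Let $\cH$ be a polarized variation of $\ZZ$-Hodge structure on $X_0$ with Hodge types $(1,-1)$, $(0,0)$, $(-1,1)$; this is weight two, up to a Tate twist. We scale the polarization $Q$ so that it is integral, even, and positive on real classes of type $(0,0)$. Put $p=\rk F^1\cH$, and assume that $p\geq1$. A flat real section $h$ has type $(0,0)$ exactly where the holomorphic section
\[
 \eps(h)=Q(h,-)\quad\text{of}\quad \cE=(F^1\cH)^*
\]
vanishes.

Fix $r\geq1$ and a monodromy-invariant union $L\subseteq(\cH_\ZZ^\vee)^r$ of cosets of $\cH_\ZZ^r$. Let $L_T$ consist of those $h=(h_1,\dots,h_r)\in L$ with $\frac12\bigl(Q(h_a,h_b)\bigr)=T$. For $\tau$ in the Siegel upper half-space of genus $r$, put $v=\operatorname{Im}\tau$ and $q^T=e^{2\pi i\tr(T\tau)}$. The theta series of Kudla and Millson is a closed $(pr,pr)$-form on $X_0$,
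\[
 \Theta(\tau)=\sum_T\Theta_T(v)\,q^T,\qquad
 \Theta_T(v)=\sum_{h\in L_T}\varphi(h,v).
\]
Here $\varphi(h,v)$ is the pullback by $\eps(h)$ of a Gaussian Thom form on $\cE^r$; see \S\ref{par:thom}. The series transforms with weight $\frac12\rk\cH$ under the metaplectic group, which acts on the characteristic function of $L$ by the Weil representation \cite{KM,G1}. In particular, it is modular for a congruence subgroup.

The problem is to extend $\Theta$ to $X$, and to identify its cohomology class in terms of algebraic cycles. Garc\'ia \cite{G2} treats the case $n=p=r=1$, and leaves the case $p>1$ as a conjecture \cite[\S1.2]{G2}. Greer and Tayou raise the question for normal crossing compactifications in \cite[\S5]{GT}. On Shimura varieties it goes back to Kudla, and there are results for divisors \cite{BZ,EGT}, for zero-cycles \cite{BRZ}, and for ball quotients (see \cite[\S4]{GT}). Particular variations with $p>1$ have also been studied: Greer \cite{Gr} obtains quasimodular forms from families of elliptic surfaces, and Garc\'ia, Greer, and Iribar L\'opez \cite{GGI} extend $\Theta$ from $\mathcal A_1\times\mathcal A_g$ across the cusp of the first factor; see also \cite{Y}.

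\subsection{The general case}

Our first result is that $\Theta$ always extends.

\begin{theorem}\label{thm:current}
The forms $\Theta_T(v)$ are integrable on $X$, and define closed currents. The series $\sum\Theta_T(v)q^T$ converges absolutely in $L^1$, locally uniformly in $\tau$. Its class $[\Theta(\tau)]\in H^{2pr}(X,\CC)$ is therefore a non-holomorphic Siegel modular form of weight $\frac12\rk\cH$.
\end{theorem}

In Chapter~\ref{chap:cycles} we construct algebraic classes $Z_T\in H^{2pr}(X,\QQ)$. They are the virtual classes of compact spaces that parametrize Hodge classes and limit Hodge classes in $L_T$. When these spaces have the expected dimension, $Z_T$ is the closure of the Noether--Lefschetz cycle plus an effective cycle on $D$. The second result says that $\sum Z_Tq^T$ is the holomorphic part of $[\Theta(\tau)]$.

\begin{theorem}\label{thm:limit}
For every $T$, every $v$, and every $\sigma>0$, one has
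\[
 [\Theta_T(v/\lambda)]=Z_T+O\bigl(\lambda^{1/2-\sigma}\bigr)\qquad\text{as }\lambda\to0^+.
\]
\end{theorem}

At a point of $D$, let $N_1,N_2,\dots$ be the logarithms of the unipotent parts of the local monodromy transformations. Let $\Sigma\subseteq D$ be the set of points where $N_iN_j\neq0$ for some $i,j$, possibly equal. It is Zariski-closed. A \emph{quasimodular form} is the constant term, with respect to $v^{-1}$, of a nearly holomorphic modular form.

\begin{theorem}\label{thm:quasi}
The image of $[\Theta_T(v)]$ in $H^{2pr}(X\setminus\Sigma,\CC)$ is a polynomial of degree at most $2pr$ in the entries of $v^{-1}$, with constant term $Z_T$. The series $\sum Z_Tq^T$ is a Siegel quasimodular form of weight $\frac12\rk\cH$ with values in $H^{2pr}(X\setminus\Sigma,\CC)$.
\end{theorem}

For $n=p=r=1$, a point of $\Sigma$ contributes an Eichler integral whose constant term is a multiple of $v^{-1/2}$ \cite{G2}. So the exponent $1/2$ cannot be improved, and $\Sigma$ cannot be omitted. In general, our results give mock modularity in the sense that $[\Theta]$ is a modular completion of $\sum Z_Tq^T$. We do not express the contribution of $\Sigma$ through Eichler integrals, and we prove nothing about modularity in Chow groups.

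\subsection{The method}

Let $V\subseteq\cH_\RR$ be the real subbundle underlying $F^1\oplus\overline{F^1}$. It is a maximal negative subbundle for $Q$, and we write $h^-$ for the projection of $h$ to $V$. For tuples, we use the norm $\|h\|^2=\sum v_{ab}(h_a,h_b)$, where $(\,,\,)$ is the Hodge inner product. The bilinear relations give
\begin{equation}\label{eq:key}
 \|h\|^2=2\tr(Tv)+2\|h^-\|^2\qquad\text{if }\tfrac12\bigl(Q(h_a,h_b)\bigr)=T.
\end{equation}
For fixed $T$, the periods of $h$ therefore control $h$ itself. At the boundary, the corresponding statement is a theorem of Schnell \cite{S}, which strengthens the main technical result of Cattani, Deligne, and Kaplan \cite{CDK}. We use it to construct $Z_T$.

Integrability depends on cancellation in the theta series. As in the work of Funke and Millson \cite{FM}, this comes from Poisson summation along isotropic subspaces. What remains after the cancellation are products of differentials of bounded functions. These functions are definable by \cite{BKT}, which makes the products integrable. To compute the class, we deform the Hodge metric to a smooth one and estimate the boundary term in Stokes' theorem. The main observation is that a class close to being Hodge is annihilated by some $\sum u_jN_j$. Its contribution is then small in the direction $\sum u_j\,\partial/\partial x_j$.

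\section{Construction of the cycles}\label{chap:cycles}

\subsection{Reduction to unipotent monodromy}

The local monodromy is quasi-unipotent \cite[(4.5)]{Sch}, and becomes unipotent on the covering of $X_0$ that trivializes $\cH_\ZZ/3\cH_\ZZ$. Choose a simple normal crossing compactification $f\colon\tilde X\to X$ of this covering. The current $\Theta$ on $X$ is obtained from the one on $\tilde X$ by applying $(\deg f)^{-1}f_*$, and we define $Z_T$ on $X$ in the same way. The logarithms of monodromy on $\tilde X$ are linear combinations of those on $X$, so $\tilde\Sigma\subseteq f^{-1}(\Sigma)$. Thus all three theorems for $\tilde X$ imply those for $X$. From now on, \emph{the local monodromy is unipotent}.

We use Deligne's canonical extension to extend $F^1\cH$ and $\cE$ to bundles on $X$ \cite{Sch}. These extensions commute with pullback. Fix a smooth hermitian metric on $\cE$ over $X$, and write $|\eps(h)|$ for the resulting norm.

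Near a point of $X$, choose coordinates $s_1,\dots,s_n$ in which $D$ is given by $s_1\cdots s_{n_0}=0$. Write $s_j=e^{2\pi iz_j}$ and $z_j=x_j+iy_j$ for all $j$, and put $N_j=0$ for $j>n_0$. On the \emph{sector} $0\leq x_j\leq1$, we identify the local system with a fixed lattice $H_\ZZ$.

\subsection{Limit Hodge classes}

We need the following result.

\begin{theorem}[Schnell]\label{thm:schnell}
Let $z(m)$ be a sequence with all $x_j(m)$ bounded and all $y_j(m)\to\infty$. Let $h(m)\in L_T$, and suppose that $|\eps(h(m))|$, evaluated at $z(m)$, is bounded. Then along a subsequence, $h(m)$ equals a constant $h$, and $\sum a_jN_jh=0$ for certain positive integers $a_j$.
\end{theorem}

This is \cite[Theorem~9.1(a),(b)]{S}, applied to the variation with lattice $(\cH_\ZZ^\vee)^r$. The hypothesis there involves a sheaf $F_{-1}\mathcal M$. Since $F^2\cH=0$, the formula in \cite[\S8]{S} shows that this sheaf is the canonical extension of $F^1\cH$.

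Let $\pi\colon X'\to X$ be a projective modification that is an isomorphism over $X_0$, with $X'$ smooth and $\pi^{-1}(D)$ a simple normal crossing divisor. Let $\mathcal T$ be the \'etal\'e space of the direct image of $L_T$ under $X_0\hookrightarrow X'$. Its points are pairs $(x',h)$ with $h$ invariant under the local monodromy at $x'$. Two sections over a connected open set agree as soon as they agree at one point. So $\mathcal T$ is a Hausdorff complex manifold, locally isomorphic to $X'$, and $\eps$ is a holomorphic section of the pullback of $\cE^r$ to $\mathcal T$.

\begin{proposition}\label{prop:compact}
For given $T$, one can choose $X'$ so that the subset $\Omega=\{|\eps|\leq1\}$ of $\mathcal T$ is compact.
\end{proposition}

\begin{proof}
By Theorem~\ref{thm:schnell}, each point of $X$ has a coordinate neighborhood in which only finitely many $h\in L_T$ satisfy $|\eps(h)|\leq2$ somewhere on the sector. Cover $X$ by finitely many such neighborhoods. For each neighborhood and each such $h$, write the condition $\sum_{j\leq n_0}a_jN_jh=0$ as a finite system of equations $\sum l_ja_j=0$ with $l_j\in\ZZ$. To each equation we attach the divisor $D_l=\sum l_jD_j$, where $D_j$ is the component of $D$ containing $s_j=0$.

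Write $D_l=D_l^+-D_l^-$ with effective $D_l^\pm$, and let $\pi$ principalize the finitely many ideals $\mathcal O(-D_l^+)+\mathcal O(-D_l^-)$. Near each point of $X'$, one of $\pm\pi^*D_l$ is then effective.

Take a sequence in $\Omega$ whose image converges to $x'\in X'$. Move each point slightly in its sheet, so that it avoids the coordinate hyperplanes on $X'$ and on $X$ and still satisfies $|\eps|\leq2$. Now apply Theorem~\ref{thm:schnell} on $X'$. Along a subsequence, the class is a constant $h$, and $\sum a_iN_i'h=0$ with all $a_i>0$. Here $N'_i=\sum_j\operatorname{ord}_{D'_i}(s_j)N_j$ belongs to the boundary component $D_i'$ through $x'$.

Up to local monodromy on $X$, which does not change the equations, $h$ is on our finite list. For each of its equations, we get $\sum a_i\operatorname{ord}_{D'_i}(\pi^*D_l)=0$. All the orders have the same sign, so they vanish. Hence $N_i'h=0$ for every $i$, and $h$ defines a section of $\mathcal T$ near $x'$. The original subsequence lies on this section, and converges to $(x',h)$.
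\end{proof}

Holmes \cite{H} uses a similar modification to extend the double ramification cycle.

\begin{definition}
The class $Z_T\in H^{2pr}(X,\QQ)$ is the direct image of the localized Euler class of $(\cE^r,\eps)$ on $\mathcal T$.
\end{definition}

The zero locus of $\eps$ is finite over $X'$, hence projective. The localized Euler class is the intersection of its normal cone with the zero section \cite[\S14.1, \S19.2]{F}, so $Z_T$ is algebraic. Theorem~\ref{thm:limit} will show that it does not depend on any choices.

\section{Local analysis of the theta series}

\subsection{Thom forms}\label{par:thom}

We use the Thom form of Mathai and Quillen \cite{MQ}, written as a Fourier integral in the manner of topological field theory \cite{CMR}. The advantage is that the exponent depends linearly on the metric and the connection.

Taking real parts identifies $F^1\cH$ with $V$, and $\cE$ with $V^*$; we orient $V^*$ accordingly. Let $f_\mu$ be a local oriented frame of $V^r$, and put $\xi_\mu=Q(h,f_\mu)$. Introduce odd variables $\chi_\mu$ and real variables $\eta_\mu$. Extend $d$ to a derivation $\sd$ by $\sd\chi_\mu=\eta_\mu$ and $\sd\eta_\mu=0$. To a metric $G$ on $V^r$ with a compatible connection $\nabla$, attach the \emph{datum}
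\[
 B=\sum G_{\mu\nu}\chi_\mu\eta_\nu-\sum A_{\mu\nu}\chi_\mu\chi_\nu,
\]
where $G_{\mu\nu}=G(f_\mu,f_\nu)$ and $A_{\mu\nu}$ is the skew part of $G(f_\mu,\nabla f_\nu)$. Put $S=\sd\bigl(2\pi i\sum\xi_\mu\chi_\mu-B\bigr)$. Explicitly,
\begin{multline}\label{eq:S}
 S=2\pi i\sum(\xi_\mu\eta_\mu+d\xi_\mu\,\chi_\mu)\\
 -\sum\bigl(G_{\mu\nu}\eta_\mu\eta_\nu+dG_{\mu\nu}\chi_\mu\eta_\nu
 +2A_{\mu\nu}\eta_\mu\chi_\nu-dA_{\mu\nu}\chi_\mu\chi_\nu\bigr).
\end{multline}
For a polynomial $P$ in $\chi,\eta$ whose coefficients are differential forms, define
\begin{equation}\label{eq:bracket}
 \br P_{h,B}=\int Pe^S\,d\chi\,d\eta .
\end{equation}
The Berezin integral in $\chi$ is normalized so that it sends $\exp(2\pi i\sum d\xi_\mu\chi_\mu)$ to $d\xi_1\wedge d\xi_2\wedge\cdots$. We omit subscripts that are clear from the context.

A change of frame substitutes $g\chi$ for $\chi$, and $g\eta+dg\,\chi$ for $\eta$. This preserves $B$, $S$, and the measure, so the construction is global. Carrying out the integral over $\eta$ in an orthonormal frame shows that $\br1_{h,B}$ is the pullback of the Mathai--Quillen form, with Gaussian factor $\exp\bigl(-\pi^2G^{-1}(\xi,\xi)\bigr)$. The Berezin integral kills derivatives in $\chi$, so $d\br P=\br{\sd P}$. For a family of data $B_\zeta$, this gives
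\begin{equation}\label{eq:trans}
 \frac{\partial}{\partial\zeta}\br1_{h,B_\zeta}=-d\br{\dot B_\zeta}_{h,B_\zeta}.
\end{equation}

The \emph{Hodge datum} $B_v$ is given by $G=\frac\pi2v^{-1}\otimes(-Q)$ and the projection of the flat connection to $V^r$. Its Gaussian factor is $e^{-2\pi\|h^-\|^2}$, and $B_{v/\lambda}=\lambda B_v$. Up to a constant, the Kudla--Millson form is
\[
 \varphi(h,v)=\br1_{h,B_v}
\]
by \cite{B}; see also \cite{G1}. By Griffiths transversality, the connection on $V$ is the Chern connection of $F^1\cH$. As $\eps(h)$ is holomorphic, $\varphi(h,v)$ has type $(pr,pr)$.

From now on, our frames are $r$ copies of a frame $f_1,\dots,f_{2p}$ of $V$. Each of $\xi_\mu,\eta_\mu,\chi_\mu$ then stands for $r$ variables. The entries of the Hodge datum are the blocks $G_{\mu\nu}=\frac\pi2v^{-1}g_{\mu\nu}$ and $A_{\mu\nu}=\frac\pi2v^{-1}a_{\mu\nu}$, where
\[
 g_{\mu\nu}=-Q(f_\mu,f_\nu),\qquad
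 a_{\mu\nu}=-\tfrac12\bigl(Q(f_\mu,df_\nu)-Q(f_\nu,df_\mu)\bigr).
\]

\subsection{Local description of the period mapping}

Up to a set of measure zero, $X$ is covered by finitely many sectors $\fS=\{0<x_j<1,\ y_j>c\}$, each relatively compact in its coordinate neighborhood. Fix one of them, and put $Y=\max(1,y_1,\dots,y_{n_0})$. Let $|h|$ be a fixed norm on $H_\CC$. The letters $c,C$ denote positive constants, and the constants in $\lesssim$ and $\asymp$ are locally uniform in $v$.

By the nilpotent orbit theorem \cite{Sch}, the extension of $F^1\cH$ has a frame
\begin{equation}\label{eq:deligne}
 \omega_a=e^{\sum z_jN_j}w_a(s),\qquad\text{with $w_a$ holomorphic in $s$.}
\end{equation}
The period mapping on $\fS$ is thus definable, by which we always mean definable in the o-minimal structure $\RR_{\mathrm{an},\exp}$.

We also need the norm estimates of \cite[Theorem~5.21]{CKS} and \cite{K}. Order the variables so that $y_1\geq\dots\geq y_n$, put $y_{n+1}=1$, and let $W^i$ be the weight filtration of $N_1+\dots+N_i$. For a common splitting of these filtrations, one has
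\[
 \|h\|^2\asymp\sum_l|h_l|^2\prod_i(y_i/y_{i+1})^{l_i}.
\]
In our case $|l_i|\leq2$. The operator $N_j$ preserves each $W^i$, and lowers it by two if $i\geq j$. Hence
\begin{equation}\label{eq:norms}
 Y^{-1}|h|\lesssim\|h\|\lesssim Y|h|,\qquad \|N_jh\|\lesssim y_j^{-1}\|h\|.
\end{equation}
If all $N_iN_j$ vanish, then $|l_i|\leq1$, and $Y$ may be replaced by $Y^{1/2}$. By \eqref{eq:norms}, the operators $e^{\pm\sum z_jN_j}$ are bounded in the Hodge norm. The Hodge norm and the smooth norm on $F^1\cH$ therefore differ by a factor at most $CY$, and so
\begin{equation}\label{eq:compare}
 Y^{-1}|\eps(h)|\lesssim\|h^-\|\lesssim Y|\eps(h)|.
\end{equation}

\subsection{Frames on Siegel sets}

By \cite[Theorem~1.5]{BKT}, the image of $\fS$ is contained in finitely many Siegel sets for the orthogonal group of $(H_\QQ,Q)$. Let us spell this out. The sector is a finite union of definable \emph{pieces}. Each piece comes with a rational Witt decomposition
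\[
 H_\QQ=\langle e_1,\dots,e_\ell\rangle\oplus U\oplus\langle e_1^*,\dots,e_\ell^*\rangle,
 \qquad e_j\in H_\ZZ,
\]
and with a fixed maximal negative subspace $U^-\subseteq U_\RR$, such that
\[
 V=\gamma\Bigl(\bigl\langle e_j^*-\tfrac12t_j^{-2}e_j:1\leq j\leq\ell\bigr\rangle\oplus U^-\Bigr),
 \qquad 0<t_1\lesssim\dots\lesssim t_\ell\lesssim1.
\]
Here $\gamma$ stays in a compact set of isometries that are unipotent and upper triangular on $e_1,\dots,e_\ell$. (If $U=0$, the last simple root gives only $t_{\ell-1}t_\ell\lesssim1$. In that case we interchange the lines spanned by $e_\ell$ and $e_\ell^*$ on the part where $t_\ell>1$.) By definable choice, $\gamma$ and the $t_j$ can be taken definable; they are then $C^2$ outside a set of measure zero. Put $t_\mu=1$ for $\mu>\ell$.

Let $h_j$ and $h_U$ now denote the components of $h$ along $e_j$ and $U$. Conjugating $\gamma$ by the diagonal part leaves it bounded, so
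\begin{equation}\label{eq:siegel}
 \|h\|^2\asymp\sum_jt_j^2|h_j|^2+|h_U|^2+\sum_jt_j^{-2}|Q(h,e_j)|^2.
\end{equation}

\begin{lemma}\label{lem:frame}
On each piece, $V$ has a definable frame
\[
 f_\mu=b_\mu-\tfrac12\sum_{\nu\leq\ell}g_{\mu\nu}e_\nu,\qquad
 g_{\mu\nu}=-Q(f_\mu,f_\nu)=\sum_{j\geq\mu,\nu}\gamma_{\mu j}\gamma_{\nu j}t_j^{-2},
\]
in which $b_\mu$ and $\gamma_{\mu j}$ are bounded and $Q(b_\mu,e_\nu)=\delta_{\mu\nu}$. Moreover,
\[
 \sum g_{\mu\nu}\eta_\mu\eta_\nu\asymp\sum t_\mu^{-2}|\eta_\mu|^2,\qquad
 a_{\mu\nu}=-\tfrac12\bigl(Q(b_\mu,db_\nu)-Q(b_\nu,db_\mu)\bigr).
\]
\end{lemma}

\begin{proof}
Write $\gamma e_j=\sum_{\mu\leq j}\gamma_{\mu j}e_\mu$, and extend this matrix by an identity block. For $\mu\leq\ell$, put
\[
 f_\mu=\sum_{j\leq\ell}\gamma_{\mu j}\,\gamma\bigl(e_j^*-\tfrac12t_j^{-2}e_j\bigr),
 \qquad b_\mu=\sum_{j\leq\ell}\gamma_{\mu j}\,\gamma e_j^*.
\]
For $\mu>\ell$, let $f_\mu=b_\mu$ run through the image under $\gamma$ of an orthonormal basis of $(U^-,-Q)$. The formulas for $f_\mu$, $g_{\mu\nu}$, and $Q(b_\mu,e_\nu)$ follow directly. The matrix $(\gamma_{\mu j}t_\mu/t_j)$ is bounded and unipotent, which gives the estimate for $g$. Finally, $Q(b_\mu,e_\nu)$ is constant, so
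\[
 Q(f_\mu,df_\nu)=Q(b_\mu,db_\nu)-\tfrac12dg_{\mu\nu}.
\]
The last term is symmetric and does not contribute to $a_{\mu\nu}$.
\end{proof}

The orientation of this frame affects only a sign. We have
\begin{equation}\label{eq:xi}
 \xi_\mu=Q(h,b_\mu)-\tfrac12\sum_{\nu\leq\ell}g_{\mu\nu}Q(h,e_\nu),\qquad
 \|h^-\|^2\asymp\sum t_\mu^2|\xi_\mu|^2.
\end{equation}

\subsection{The size of a differential form}

We say that a form has \emph{size $M$} on a definable subset of $\fS$ if it is a sum of boundedly many terms $a\,d\phi_1\wedge\dots\wedge d\phi_m$ of the following kind. The function $a$ is measurable and satisfies $|a|\lesssim M$, and the $\phi_i$ are definable and satisfy $|\phi_i|\lesssim1$. When parameters are present, the subset and the $\phi_i$ must vary in a definable family. Sizes multiply under wedge products. Smooth forms on $X$ have size $1$, and so do the $dx_j$.

\begin{lemma}\label{lem:size}
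If a form $\Xi$ of degree $2n$ has constant size $M$, then $\int|\Xi|\lesssim M$.
\end{lemma}

\begin{proof}
Almost all fibers of $\phi=(\phi_1,\dots,\phi_{2n})$ are finite, and o-minimality bounds the cardinality of the finite ones uniformly in the family \cite{vdD}. Since $\phi$ takes values in a fixed cube, the area formula bounds $\int|d\phi_1\wedge\dots\wedge d\phi_{2n}|$.
\end{proof}

\subsection{Poisson summation}

For $0\leq k\leq\ell$, let $E_k=(\RR e_1+\dots+\RR e_k)^r$, and let $E_{k,\ZZ}$ be the lattice generated by the $e_j$. Call $h\in L$ \emph{$k$-reduced} if $h\perp E_k$ and $h_j\in[0,1)^r$ for $j\leq k$. All elements of $h+E_k$ then have the same matrix $T$. Put
\[
 \Delta=\min_{e\in E_k}\|h+e\|,\qquad\rho=\min_{e\in E_k}\|(h+e)^-\|.
\]
From \eqref{eq:key} and \eqref{eq:xi}, we get
\begin{equation}\label{eq:rho}
 \Delta^2=2\tr(Tv)+2\rho^2,\qquad\rho^2\asymp\sum_{\mu>k}t_\mu^2|\xi_\mu|^2.
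\end{equation}
The next lemma is a quantitative version of the argument by which Funke and Millson \cite{FM} extend $\Theta$ to the Borel--Serre compactification.

\begin{lemma}\label{lem:poisson}
Let $0<\lambda\leq1$, let $P$ be $1$ or $\lambda B_v$, and let $h$ be $k$-reduced. Then
\[
 \sum_{e\in E_{k,\ZZ}}\br P_{h+e,\lambda B_v}=\sum_{m\in(\ZZ^r)^k}\Phi_m(h),
 \qquad\Phi_0(h)=\int_{E_k}\br P_{h+e,\lambda B_v}\,de,
\]
where $\Phi_m(h)$ is the integral \eqref{eq:bracket} with $\eta_\mu$ set equal to $m_\mu$ for $\mu\leq k$. Let $j$ be the first index with $m_j\neq0$, or $j=k+1$ if $m=0$. Then $\Phi_m(h)$ has size
\[
 \Bigl(\frac{1+|h|+|m|}{\lambda t_j}\Bigr)^{C}
 \exp\Bigl(-\frac{2\pi\rho^2}{\lambda}-c\lambda\sum_{\mu\leq k}\frac{|m_\mu|^2}{t_\mu^2}\Bigr).
\]
Only the differentials of $t_\mu$, $\gamma_{\mu j}$, and $b_\mu$ are needed, so these sizes can be summed.
\end{lemma}

\begin{proof}
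Adding $e\in E_k$ to $h$ adds its coordinates to $\xi_1,\dots,\xi_k$, and changes nothing else in \eqref{eq:S}. The two identities are therefore Poisson summation and Fourier inversion.

In $\Phi_m(h)$ we have $\eta_\nu=0$ for $\nu<j$. By \eqref{eq:S} and \eqref{eq:xi}, the quantities $g_{\mu\nu}$ and $dg_{\mu\nu}$ thus occur only with $\nu\geq j$, and then they have size $t_j^{-3}$. The forms $a_{\mu\nu}$ and $da_{\mu\nu}$ have size $1$. The integrand is consequently $\exp\bigl(2\pi i\sum\xi_\mu\eta_\mu-\lambda G(\eta,\eta)\bigr)$ times a polynomial in $\eta$, whose coefficients have size $\bigl((1+|h|)/t_j\bigr)^C$.

Complete the square in the variables $\eta_\mu$ with $\mu>k$. The minimum of $G(\eta,\eta)$ is at least $c\sum|m_\mu|^2/t_\mu^2$. The Fourier transform of the remaining Gaussian is a multiple of $e^{-2\pi\rho^2/\lambda}$, because $\rho$ is the norm of the restriction of $Q(h,-)$ to $V^r\cap E_k^\perp$. The determinant and the moments contribute only the stated polynomial factor.
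\end{proof}

The \emph{level} of $h$ is the largest $k$ with $h\perp E_k$. The classes of level $k$ in $L_T$ form a union of cosets of $E_{k,\ZZ}$. Suppose that $h$ is $k$-reduced and of level $k$. If $k<\ell$, then $|Q(h,e_{k+1})|\geq1$ by integrality. In all cases, \eqref{eq:siegel} gives
\[
 t_{k+1}^{-1}\lesssim1+\Delta,\qquad|h|\lesssim(1+\Delta)^2.
\]
For $m\neq0$, the factor $t_j^{-C}$ is absorbed by the exponential at the cost of a power of $\lambda$. The sum over the coset of $h$ therefore has size
\begin{equation}\label{eq:coset}
 \lambda^{-C}(1+\Delta)^Ce^{-2\pi\rho^2/\lambda}
 =\lambda^{-C}e^{2\pi\tr(Tv)/\lambda}(1+\Delta)^Ce^{-\pi\Delta^2/\lambda}.
\end{equation}

\subsection{Proof of Theorem \ref{thm:current}}

We have $(1+\Delta)^Ce^{-\pi\Delta^2}\lesssim e^{-c|h|}$, which is summable over $L$. By \eqref{eq:coset} and Lemma~\ref{lem:size},
\begin{equation}\label{eq:growth}
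 \sum_Te^{-2\pi\tr(Tv)/\lambda}\int_{X_0}|\Theta_T(v/\lambda)\wedge\beta|\lesssim\lambda^{-C}
 \qquad(0<\lambda\leq1)
\end{equation}
for every bounded form $\beta$ on $X$ of complementary degree. This proves the assertions about integrability and convergence. It also shows that $\Theta_T(v)$ has size $1$ for fixed $T$.

To prove closedness, let $s_D$ be a section defining $D$. Using a smooth metric, put $\Lambda=-\frac1{2\pi}\log|s_D|$. Locally, $\Lambda-\sum_{j\leq n_0}y_j$ is smooth on $X$. Define
\[
 \kappa_R=\kappa(\Lambda/R),
\]
where $\kappa$ is smooth, equal to $1$ on $(-\infty,1]$, and equal to $0$ on $[2,\infty)$. On the support of $d\kappa_R$ we have $Y\asymp R$. The functions $y_j/R$ with $j\leq n_0$ are bounded there, so $d\kappa_R$ has size $1$.

Let $J$ be the automorphism of the algebra of forms induced by the complex structure. As $J\,dy_j=\pm dx_j$, the form $J\,d\kappa_R$ has size $1/R$. Now $J$ fixes $\Theta_T$ and all forms of top degree. For a smooth form $\beta$, we therefore get
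\[
 \int\kappa_R\,\Theta_T\wedge d\beta=-\int d\kappa_R\wedge\Theta_T\wedge\beta
 =-\int J\,d\kappa_R\wedge\Theta_T\wedge J\beta=O(1/R).
\]
Letting $R\to\infty$ finishes the proof. \qed

\section{The holomorphic part}

\subsection{Boundary terms}

Fix $T$, $v$, and a smooth closed form $\beta$ on $X$ of degree $2n-2pr$. Constants may now depend on these. For a datum $B$, put
\[
 \cI_R(B)=\int\kappa_R\sum_{h\in L_T}\br1_{h,B}\wedge\beta.
\]
By \eqref{eq:key}, the sum converges with all its derivatives on compact subsets of $X_0$. Stokes' theorem and \eqref{eq:trans} give
\begin{equation}\label{eq:stokes}
 \frac{d}{d\zeta}\cI_R(B_\zeta)=\int d\kappa_R\wedge\sum_{h\in L_T}\br{\dot B_\zeta}_{h,B_\zeta}\wedge\beta.
\end{equation}

Besides $B_v$, we use two other data. The first, $B^{\sm}$, comes from our smooth metric and its Chern connection. For the second, choose for each component $D_i$ of $D$ a real one-form $\vartheta_i$ on $X\setminus D_i$ such that $\vartheta_i-dx_i$ is smooth across $D_i$ in local coordinates. One obtains it by cutting off a multiple of $J\,d\log|s_{D_i}|$. We take its support so close to $D_i$ that $N_i$ is single-valued there, and that it meets only those of our coordinate neighborhoods in which $D_i$ appears. Put
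\[
 \Pi_i=\tfrac\pi2\sum Q(f_\mu,N_if_\nu)\,\chi_\mu v^{-1}\chi_\nu,\qquad
 B_v'=B_v-\sum_i\vartheta_i\Pi_i.
\]
Then $B'_v$ has the same metric as $B_v$, but a different connection. This is the usual way of making an invariant connection basic for a circle action \cite{MQ}.

We measure coefficients of forms with respect to $dx_j,dy_j$ for $j\leq n_0$, and $ds_j,d\bar s_j$ for $j>n_0$. Call a form \emph{negligible} if its coefficients decrease faster than every power of $R$. In these coordinates, the support of $\kappa_R$ has volume $O(R^n)$, so negligible forms do not affect our limits.

Let $B_0$ and $B_1$ be linear combinations, with bounded coefficients, of $B_v$, $B_v'$, $B'_{v_0}$, and $B^{\sm}$, where $v_0$ is fixed. Assume that the metric $G_0$ of $B_0$ is at least $R^{-C}$ times the smooth one. In the real frame given by \eqref{eq:deligne}, all entries and their derivatives are $O(R^C)$ for $Y\lesssim R$. The coefficients of $\br1_{h,B_0}$ and $\br{B_1}_{h,B_0}$ are therefore bounded by
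\begin{equation}\label{eq:crude}
 R^C(1+|h|)^C\exp\bigl(-\pi^2G_0^{-1}(\xi,\xi)\bigr).
\end{equation}
If $h$ has matrix $T$, then $|h|\lesssim R(1+\|h^-\|)$ by \eqref{eq:key} and \eqref{eq:norms}. It follows that the sum of \eqref{eq:crude} over $L_T$ is $O(R^C)$. The same is true for its integral over $h+E_k$ when $h\in L_T$ is $k$-reduced.

Given $0<\alpha\leq1$, let $I=\{j\leq n_0:y_j\geq\alpha Y\}$. For a unit vector $u\in\RR^I$, put $N_u=\sum u_jN_j$ and $\Pi_u=\sum u_j\Pi_j$. Let $\iota$ denote contraction with $\partial_u=\sum u_j\,\partial/\partial x_j$.

\begin{lemma}\label{lem:contract}
Let $c_i$ be the coefficient of $B_v$ in $B_i$. If $Y\asymp R$ and $N_uh=0$, then
\[
 \iota\br{B_1}_{h,B_0}=\br{c_1\Pi_u-c_0B_1\,\sd\Pi_u}_{h,B_0},
\]
up to an error bounded by $e^{-cR}$ times \eqref{eq:crude}.
\end{lemma}

\begin{proof}
Both sides are independent of the frame, so we use the one given by \eqref{eq:deligne}. Write $\equiv$ for equality up to exponentially small terms, together with derivatives. As a vector field on $X$, we have $\partial_u\equiv0$. Hence $\partial_uf_\mu\equiv N_uf_\mu$ and $\iota\vartheta_j\equiv u_j$, where $u_j=0$ for $j\notin I$.

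The operator $N_u$ is skew, kills $h$, and commutes with every $N_j$. So the Lie derivatives of $\xi_\mu$ and $B_0$ along $\partial_u$ are $\equiv0$. Moreover $\iota a_{\mu\nu}\equiv-Q(f_\mu,N_uf_\nu)$, whence $\iota B_v\equiv\Pi_u$. The contractions of $B_v'$, $B'_{v_0}$, and $B^{\sm}$ are $\equiv0$. Cartan's formula now gives $\iota S\equiv c_0\,\sd\Pi_u$. Apply $\iota$ to $B_1e^S$, remembering that $B_1$ is odd.
\end{proof}

Every form $\Xi$ of top degree satisfies $\Xi=dx_u\wedge\iota\Xi$, where $dx_u=\sum u_jdx_j$. Both $\iota\,d\kappa_R$ and $\iota\beta$ are exponentially small. For a form $\psi$ of degree $2pr-1$ with coefficients $O(R^C)$, we conclude that
\begin{equation}\label{eq:top}
 d\kappa_R\wedge\psi\wedge\beta=-dx_u\wedge d\kappa_R\wedge\iota\psi\wedge\beta
 \quad\text{up to a negligible form.}
\end{equation}

\subsection{Classes that are close to being Hodge}

The following lemma supplies the vector $u$. It is close in spirit to \cite[Theorem~2.16]{CDK}, but the distance to $F^0$ only has to be smaller than a fixed constant.

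\begin{lemma}\label{lem:dependent}
There are $\alpha,\delta>0$ with the following property. If $Y\geq1/\delta$, and if $h\in L_T$ satisfies $\|h^-\|\leq\delta$, then the vectors $N_jh$ with $j\in I$ are linearly dependent.
\end{lemma}

\begin{proof}
Otherwise there is a sequence of counterexamples with $\alpha,\delta\to0$. Pass to a subsequence that lies in one piece and along which $s$, $x_j$, $t_\mu$, and $y_j/Y$ (for $j\leq n_0$) converge. Let $a_j=\lim y_j/Y$. The vectors $N_jh$ with $a_j>0$ are eventually independent, so it suffices to show that $\sum a_jN_jh=0$.

Let $k$ be such that $t_\mu\to0$ exactly for $\mu\leq k$. The norm $\|h\|$ is bounded by \eqref{eq:key}. By \eqref{eq:siegel} and integrality, we eventually have $h=h'+e$, with $e\in E_{k,\ZZ}$ and with $h'$ bounded and $k$-reduced. We may assume that $h'$ is constant. By \eqref{eq:xi}, the numbers $\xi_\mu(h')$ are bounded, and they agree with $\xi_\mu(h)$ for $\mu>k$. Hence $\|(h')^-\|\to0$. From \eqref{eq:norms} we get
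\begin{equation}\label{eq:kill}
 |N_je_\mu|\lesssim Y\|N_je_\mu\|\lesssim t_\mu Y/y_j.
\end{equation}
Thus $N_je=0$ whenever $a_j>0$, and we may replace $h$ by $h'$.

Consider the limit mixed Hodge structure $(W,F)$ at the limit point. In what follows, only those $j$ with $y_j\to\infty$ are included in sums; the remaining factors in \eqref{eq:deligne} converge, and we absorb them into $w_a$. Since $W_{-3}=0$, the vectors in $W_{-1}$ are killed by these $N_j$, and their Hodge norms tend to zero by the norm estimates. As $\|h\|$ is bounded, the entries of $h$ lie in $W_{-1}^\perp=W_0$. So those of $N_jh$ lie in $W_{-2}$, and $N_iN_jh=0$. Consequently,
\[
 Q(h,\omega_a)=Q(h,w_a)-\sum z_jQ(N_jh,w_a).
\]
The left-hand side is $O(Y\|h^-\|)=o(Y)$. Dividing by $Y$, we find that $\sum a_jN_jh$ is orthogonal to the limit of $F^1$. Its entries therefore lie in $W_{-2}\cap F^0\cap H_\RR=0$.
\end{proof}

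Fix $\alpha$ and $\delta$ that work on all our sectors. By \eqref{eq:kill},
\begin{equation}\label{eq:kill2}
 \text{if $j\in I$ and $N_je_\mu\neq0$, then $t_\mu\gtrsim1$.}
\end{equation}

\subsection{Proof of Theorem \ref{thm:limit}}

We join $\lambda B_v$ to a smooth datum by the three straight segments
\[
 \lambda B_v\ \longrightarrow\ R^{-3}B_v\ \longrightarrow\ R^{-3}B_v'\ \longrightarrow\ R^{-3}B^{\sm},
\]
and estimate \eqref{eq:stokes} on each. Fix a small $\sigma>0$. In Steps 1--3, we prove that
\begin{equation}\label{eq:main}
 \Bigl|\int d\kappa_R\wedge\sum_{h\in L_T}\br{\lambda B_v}_{h,\lambda B_v}\wedge\beta\Bigr|
 \lesssim\lambda^{-C\sigma}\bigl(\lambda^{1/2}+R^{-1}\bigr)
\end{equation}
for all sufficiently small $\lambda\geq R^{-3}$. The constant $C$ in the exponent does not depend on $\sigma$.

\step1 We discard most of the terms. At a point of a piece, let $k$ be the largest index with $t_k\leq\lambda^{1/2+\sigma}$, or $k=0$ if there is none. This divides the piece into definable subsets.

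A class that is not orthogonal to $E_k$ has level $k'<k$. With respect to $E_{k'}$, it satisfies $\Delta\gtrsim t_k^{-1}\geq\lambda^{-1/2}$. By \eqref{eq:coset}, these classes together contribute a form of size $\lambda$.

To the other classes, we apply Lemma~\ref{lem:poisson} with our $k$. A $k$-reduced class satisfies $|h|\lesssim(1+\rho)/\lambda$, by \eqref{eq:siegel} and \eqref{eq:rho}. If $m\neq0$, then $\lambda/t_j^2\gtrsim t_j^{-\sigma}$ and $\lambda^{-1}\lesssim t_j^{-2}$. The exponential then dominates all the polynomial factors, including the number of classes. So the terms with $m\neq0$ together have size $\lambda$. The same is true for the terms with $m=0$ and $\rho>\lambda^{1/2-\sigma}$.

We are left with the forms $\Phi_0(h)$ for which $\rho\leq\lambda^{1/2-\sigma}$. Here $\Delta\lesssim1$. By \eqref{eq:siegel}, the components $h_U$ and $Q(h,e_\nu)$ are bounded, and $Q(h,e_\nu)\neq0$ forces $t_\nu\gtrsim1$. So \eqref{eq:xi} gives $\xi_\mu=h_\mu+O(1)$ for $\mu\leq\ell$. For $\mu>k$, we get $|\xi_\mu|\lesssim\lambda^{-2\sigma}$ from \eqref{eq:rho}. Hence $|h|\lesssim\lambda^{-2\sigma}$, and only $O(\lambda^{-C\sigma})$ classes occur on the entire piece. It is enough to prove \eqref{eq:main} for one such $\Phi_0(h)$, on the definable set where it occurs.

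\step2 We rescale the frame. Put $\varrho_\mu=1$ for $\mu\leq k$, and $\varrho_\mu=\lambda^{1/2}/t_\mu$ for $\mu>k$. Then $\lambda^{1/2}\lesssim\varrho_\mu\leq\lambda^{-\sigma}$. In the frame $\tilde f_\mu=f_\mu/\varrho_\mu$, we have
\[
 \tilde\xi_\mu=\frac{\xi_\mu}{\varrho_\mu},\qquad
 \tilde g_{\mu\nu}=\frac{g_{\mu\nu}}{\varrho_\mu\varrho_\nu},\qquad
 \tilde a_{\mu\nu}=\frac{a_{\mu\nu}}{\varrho_\mu\varrho_\nu}
 +\tfrac12\tilde g_{\mu\nu}\,d\log\frac{\varrho_\mu}{\varrho_\nu}.
\]
The form $\Phi_0(h)$ is still obtained by setting $\eta_1=\dots=\eta_k=0$. Therefore $\tilde g_{\mu\nu}$ occurs only when one of its indices exceeds $k$, and then $|\lambda\tilde g_{\mu\nu}|\lesssim\lambda^{-\sigma}$. The block of $\lambda\tilde g$ with $\mu,\nu>k$ is comparable to the identity. Finally,
\[
 |\tilde\xi_\mu|\lesssim\lambda^{-\sigma},\qquad
 \lambda/(\varrho_\mu\varrho_\nu)\lesssim1,\qquad|\log\varrho_\mu|\lesssim\lambda^{-\sigma}.
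\]
All these functions vary in a definable family. So every coefficient in $\lambda B_v$ and in \eqref{eq:S} has size $\lambda^{-C\sigma}$, and the integral over $\eta$ is taken against a Gaussian of bounded width.

\step3 We gain a small factor by contraction. Subdivide so that $I$ is constant. For small $\lambda$, the coset $h+E_{k,\ZZ}$ contains a class whose negative part has norm at most $\rho+C\lambda^{1/2}\leq\delta$. Also $N_jE_k=0$ for $j\in I$, by \eqref{eq:kill2}. Lemma~\ref{lem:dependent} therefore gives a unit vector $u\in\RR^I$, depending only on $h$, $k$, and $I$, with $N_u(h+E_k)=0$. Integrating Lemma~\ref{lem:contract} over $E_k$, we obtain, up to a negligible form,
\begin{equation}\label{eq:iota}
 \iota\Phi_0(h)=\int_{E_k}\br{\lambda\Pi_u-\lambda B_v\,\sd(\lambda\Pi_u)}_{h+e,\lambda B_v}\,de.
\end{equation}
The integral over $E_k$ again sets $\eta_1=\dots=\eta_k=0$.

There are two bounds for the coefficients of $\Pi_u$:
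\[
 |Q(f_\mu,N_uf_\nu)|\lesssim(Rt_\mu t_\nu)^{-1},\qquad|Q(f_\mu,N_uf_\nu)|\lesssim1.
\]
The first follows from \eqref{eq:norms}. The second holds because $f_\mu$ is bounded modulo $\ker N_u$, by Lemma~\ref{lem:frame} and \eqref{eq:kill2}. Use the first when $\mu,\nu>k$, and the second otherwise. In the frame $\tilde f_\mu$, the coefficients of $\lambda\Pi_u$ are then definable functions bounded by a multiple of $\lambda^{1/2}+R^{-1}$. Their differentials have that size too.

By Step 2, the right-hand side of \eqref{eq:iota} has size $\lambda^{-C\sigma}(\lambda^{1/2}+R^{-1})$. Now \eqref{eq:top} and Lemma~\ref{lem:size} prove \eqref{eq:main}. Integrating against $d\lambda/\lambda$ gives
\[
 |\cI_R(\lambda B_v)-\cI_R(R^{-3}B_v)|\lesssim\lambda^{1/2-C\sigma}+R^{3C\sigma-1}.
\]

\step4 On the second segment, put $\lambda=R^{-3}$ and $B_\zeta=\lambda(B_v-\zeta\sum\vartheta_j\Pi_j)$. Since $t_1\gtrsim1/R$, we have $k=0$. The classes with $\|h^-\|>\lambda^{1/2-\sigma}$ are negligible by \eqref{eq:crude}. As in Step 1, only $O(\lambda^{-C\sigma})$ others occur.

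In the frame $\tilde f_\mu$, each $\lambda\Pi_j$ has bounded definable coefficients by \eqref{eq:norms}. The forms $\vartheta_j$ and $d\vartheta_j$ have size $1$. So the conclusion of Step 2 holds for $B_\zeta$ and $\dot B_\zeta$. Step 3 applies with $c_0=(1-\zeta)\lambda$ and $c_1=-\lambda$ in Lemma~\ref{lem:contract}, and gives
\[
 |\cI_R(R^{-3}B_v)-\cI_R(R^{-3}B_v')|\lesssim R^{3C\sigma-1}.
\]

\step5 On the third segment, the metric is at most $C/R$ times the Hodge metric. The Gaussian in \eqref{eq:crude} is thus at most $e^{-cR\|h^-\|^2}$, and the classes with $\|h^-\|>\delta$ are negligible. For every other class, Lemma~\ref{lem:dependent} provides a vector $u$, and Lemma~\ref{lem:contract} applies with $c_0=c_1=0$. By \eqref{eq:top}, the whole integrand in \eqref{eq:stokes} is negligible. Hence
\[
 \cI_R(R^{-3}B_v')-\cI_R(R^{-3}B^{\sm})\to0.
\]

\step6 It remains to compute the limit of $\cI_R(R^{-3}B^{\sm})$. The classes with $|\eps(h)|>1$ are negligible, by \eqref{eq:compare} and \eqref{eq:crude}. The others contribute
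\[
 \int_\Omega\kappa_R\,\eps^*U_R\wedge\beta,
\]
where $U_R$ is a smooth Gaussian Thom form of width $R^{-3/2}$, and $\Omega\subseteq\mathcal T$ is compact by Proposition~\ref{prop:compact}. With respect to a smooth metric on $\mathcal T$, the form $\eps^*U_R$ is $O(R^C)$ on $\Omega$. The part of $\Omega$ where $\kappa_R\neq1$ has exponentially small volume. So we may omit $\kappa_R$.

On the unit ball bundle, $U_R$ differs by an exponentially small form from a Thom form with support in the open ball bundle. To see this, cut off the primitive that \eqref{eq:trans} provides away from the zero section. The integral therefore tends to $\int_XZ_T\wedge\beta$.

By Theorem~\ref{thm:current}, $\cI_R(\lambda B_v)$ tends to $\int_X\Theta_T(v/\lambda)\wedge\beta$. Taking $\sigma$ small and letting $R\to\infty$, we find that
\[
 \int_X\bigl([\Theta_T(v/\lambda)]-Z_T\bigr)\wedge\beta=O\bigl(\lambda^{1/2-C\sigma}\bigr).
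\]
The theorem follows by Poincar\'e duality. \qed

\section{Degenerations with $N^2=0$}

\subsection{Proof of Theorem \ref{thm:quasi}}

Let $\beta$ be a closed form with compact support in $X\setminus\Sigma$, and cover its support by coordinate neighborhoods in which all $N_iN_j$ vanish. Fix a positive definite matrix $v_0$, and consider the segment
\[
 B_\zeta=B_v+\zeta(B'_{v_0}-B'_v),\qquad0\leq\zeta\leq1.
\]
All its metrics are comparable to the Hodge metric. We claim that the integrand in \eqref{eq:stokes} is negligible.

At a given point, choose $j$ with $y_j=Y$, and let $u$ be the $j$-th unit vector. If $N_jh\neq0$, then the sharper form of \eqref{eq:norms} gives
\[
 1\lesssim|N_jh|\lesssim R^{1/2}\|N_jh\|\lesssim R^{-1/2}\|h\|.
\]
So $\|h^-\|^2\gtrsim R$, and these classes are negligible. By Lemma~\ref{lem:contract} and \eqref{eq:top}, it remains to consider
\begin{equation}\label{eq:rest}
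 \sum_{h\in L_T,\ N_jh=0}\br{\dot B_\zeta\,\sd\Pi_j}_{h,B_\zeta}.
\end{equation}

The space $E=(N_jH_\RR)^r$ is rational and isotropic, and $E^\perp=(\ker N_j)^r$. The index set in \eqref{eq:rest} is therefore a union of cosets of $E\cap H_\ZZ^r$. We apply Poisson summation to each coset.

The skew form $Q(-,N_j-)$ factors through $H_\RR/\ker N_j$. Hence $\Pi_j$ is a linear combination, with constant coefficients, of products $\chi(e)\chi(e')$. Here $e,e'\in E$, and $\chi(e)=\sum Q(e,f_\mu)\chi_\mu$. Since $S$ is linear in $h$, we have
\[
 2\pi i\br{P\,\sd\chi(e)}_h=\frac{d}{dt}\Big|_{t=0}\br P_{h+te}
\]
for every $P$ that does not depend on $h$. Thus the summand in \eqref{eq:rest} is a sum of derivatives along $E$, and its zeroth Fourier coefficient vanishes.

For $e\in E$, the sharper form of \eqref{eq:norms} gives $\|e\|^2\lesssim|e|^2/R$. On $h+E$, the summand is consequently a polynomial times a Gaussian of width at least $cR^{1/2}$. Its $m$-th Fourier coefficient is
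\[
 O\bigl(R^C(1+\rho+|m|)^Ce^{-c\rho^2-cR|m|^2}\bigr),\qquad\rho=\min_{e\in E}\|(h+e)^-\|.
\]
The number of cosets with $\rho\leq a$ is $O\bigl(R^C(1+a)^C\bigr)$. So \eqref{eq:rest} is negligible, and the claim is proved.

It follows that
\[
 \int_X\Theta_T(v)\wedge\beta=\lim_{R\to\infty}\cI_R\Bigl(B'_{v_0}+\sum\vartheta_i\Pi_i\Bigr).
\]
On the right, $v$ enters only through the factor $\exp\bigl(-\sum\sd(\vartheta_i\Pi_i)\bigr)$. Its exponent is linear in $v^{-1}$ and has positive degree as a differential form. For each $R$, we therefore have a polynomial in $v^{-1}$ of degree at most $2pr$. A pointwise limit of such polynomials on an open set is again one. By Theorem~\ref{thm:limit}, its constant term is $\int Z_T\wedge\beta$. Poincar\'e duality on $X\setminus\Sigma$ gives the first assertion.

If $T$ is not positive semidefinite, then $\tr(Tv)<0$ on an open cone. By \eqref{eq:growth}, the polynomial decays exponentially along the rays of that cone, so it is zero. For the other $T$, apply \eqref{eq:growth} with $\lambda=1$ on an open set of small matrices $v$. It shows that the coefficients of the polynomial are $O(e^{\sigma\tr T})$ for every $\sigma>0$. So $\int\Theta(\tau)\wedge\beta$ is a polynomial in $v^{-1}$ with holomorphic coefficients. Finally, the Weil representation commutes with monodromy. The expansion at any other cusp is therefore a linear combination of series of the same kind, for other choices of $L$. Thus $\int\Theta(\tau)\wedge\beta$ is a nearly holomorphic modular form. \qed

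\subsection{Two classes of examples}

\begin{corollary}
In each of the following cases, $\sum Z_Tq^T$ is a Siegel quasimodular form with values in $H^{2pr}(X,\CC)$, for every $r$ and every simple normal crossing compactification $X$.
\begin{enumerate}
\item[(a)] $\cH$ is the primitive second cohomology of a smooth projective family of surfaces, all of whose one-parameter degenerations have, after base change, a semistable model without triple points.
\item[(b)] $X_0$ is a unitary Shimura variety of any signature, with neat level, attached to a hermitian lattice over an imaginary quadratic field, and $\cH$ is the variation whose Hodge loci are the special cycles.
\end{enumerate}
\end{corollary}

\begin{proof}
It suffices to show that $\Sigma$ is empty. In (a), the weight spectral sequence shows that $N^2=0$ for every one-parameter degeneration. Hence $(\sum a_jN_j)^2=0$ for all positive integers $a_j$, and so $N_iN_j=0$. In (b), the field splits $\cH_\CC$ into two flat summands, each of which has only two Hodge types. Deligne's bigrading of a limit mixed Hodge structure respects these summands, and $N_j$ has type $(-1,-1)$. Again $N_iN_j=0$.
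\end{proof}

\end{document}
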